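\documentclass[a4paper]{article}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\calC}{\mathcal{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PTIME}{\textnormal{\textbf{P}}}
\newcommand{\NP}{\textnormal{\textbf{NP}}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\poly}{poly}

\title{Quasi-linear algorithms and NP-hardness for the curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We compute the Nielsen--Thurston type and the canonical curve system of a mapping class of word length $n$ in time $O(n \log^3 n)$, with a constant that is polynomial in the complexity of the surface.
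On a fixed surface we also compute
\begin{itemize}
\item distances and (compressed) tight geodesics in the curve graph, and
\item asymptotic translation lengths
\end{itemize}
in time $O(n \log^4 n)$.
We prove that both of these problems become NP-hard when the surface is part of the input.
\end{abstract}

\noindent\textbf{Keywords.} curve graph, mapping class group, Nielsen--Thurston classification, canonical curve system, quasi-linear time, NP-completeness.

\smallskip
\noindent\textbf{Mathematics Subject Classification (2020):} 57K20, 20F10, 68Q17

\section{Introduction}

Thurston sorted the elements of the mapping class group $\Mod(S)$ into three types: periodic, reducible and pseudo-Anosov \cite{FM, FLP}.
A reducible class $f$ of infinite order has a distinguished invariant multicurve, its \emph{canonical curve system} $\sigma(f)$, which cuts it into periodic and pseudo-Anosov pieces \cite{BLM}.
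The classification is reflected in the action of $f$ on the \emph{curve graph} $\calC(S)$, whose vertices are curves and whose edges record disjointness.
Writing $d_S$ for the distance in this graph, $f$ is pseudo-Anosov exactly when its \emph{asymptotic translation length} $\ell(f) = \lim d_S(c, f^k(c))/k$ is positive \cite{MMI}.

Bell and Webb \cite{BW} gave polynomial-time algorithms, on each fixed surface, for four problems: finding a geodesic in $\calC(S)$, the number $\ell(f)$, the type of $f$ and the multicurve $\sigma(f)$.
This raises two questions.
What is the degree of the polynomial, and must the surface be fixed?
We answer both questions for all four problems.

Let $\xi$ be the number of curves in a pants decomposition of $S$.
We define the complexity of an input in Section~\ref{sub:complexity}.
Roughly, it is the word length of a mapping class and the number of digits in the coordinates of a curve.

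\begin{theorem}
\label{thrm:canonical}
Given a surface $S$, closed or punctured, and $f \in \Mod(S)$ of complexity $n$, the Nielsen--Thurston type of $f$ and its canonical curve system can be computed in time $\poly(\xi) \, n \log^3 n$.
\end{theorem}

The dependence on $n$ is optimal up to the logarithmic factor.
The closest earlier results are the following.
\begin{itemize}
\item The algorithms of Bell and Webb \cite{BW} are polynomial in $n$, of unspecified degree, and they enumerate sets of size at least exponential in $\xi$.
\item Baroni \cite{Baroni} decides the type in time polynomial in both $n$ and $\xi$, by coarsely estimating distances in $\calC(S)$.
That theorem does not provide $\sigma(f)$.
\item Margalit--Strenner--Taylor--Yurtta\c{s} \cite{MSTY} find the stretch factor and foliations of a class that is known to be pseudo-Anosov in time $\poly(\xi) \, n^2$.
Related polynomial-time algorithms for the type and for $\sigma(f)$, due to Margalit--Strenner--Yurtta\c{s}, are announced in \cite{BW}.
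\item For braids, Calvez \cite{Calvez} decides the type in quadratic time when the number of strands is fixed.
An algorithm of Gonz\'alez-Meneses and Wiest \cite{GW} is also polynomial in the number of strands, subject to a conjecture.
\item Bell and Schleimer \cite{BS} solve the word problem, and so detect periodic classes, in time $\poly(\xi) \, n \log^3 n$.
We rely on their algorithm for intersection numbers.
\end{itemize}
We know of no earlier subquadratic algorithm for the type, even with $S$ fixed, and of no earlier algorithm for $\sigma(f)$ proved to be polynomial in both $n$ and $\xi$.

The other two problems are also quasi-linear on each surface.

\begin{theorem}
\label{thrm:geodesic}
Let $S$ be fixed.
The distance between two curves of total complexity $n$, together with a tight geodesic joining them, can be computed in time $O(n \log^4 n)$.
So can $\ell(f)$ for a mapping class $f$ of complexity $n$.
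\end{theorem}

The coordinates of a whole geodesic may occupy about $n^2$ bits.
We therefore return it in a compressed form, from which any one term can be recovered in time $O(n \log^3 n)$.

Unless $\PTIME = \NP$, the surface cannot be allowed to vary in Theorem~\ref{thrm:geodesic}, even if we settle for polynomial time.

\begin{theorem}
\label{thrm:hardness}
Given $S$, curves $a$ and $b$, and an integer $k$, it is \NP--complete to decide whether $d_S(a,b) \leq k$.
Given $S$, a pseudo-Anosov class $f$ and an integer $k$, it is \NP--hard to decide whether $\ell(f) \leq k$.
It is also \NP--hard to approximate either quantity to within an additive error that is polynomial in $\xi$.
\end{theorem}

In particular, the multiplicative error in Baroni's distance estimate cannot be removed.
Our reduction uses surfaces of growing genus.
We do not settle the case in which only the number of punctures grows.

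To prove Theorem~\ref{thrm:canonical} we run Rauzy induction on the image of a pants decomposition under a power of $f$.
The induction has a few bands, each of which becomes narrower and taller as it proceeds.
The main new observation, Proposition~\ref{prop:candidates}, is that every active subsurface of $f$ can be found by inspecting each band only at the moment when its height overtakes its width.
It can be viewed as a combinatorial counterpart of the fact that subsurfaces with large projection show up along Teichm\"uller geodesics \cite{RafiShort} and splitting sequences \cite{MMS}.

For Theorem~\ref{thrm:geodesic} we keep the strategy of Bell and Webb, but carry out each part of it in local coordinates.
For Theorem~\ref{thrm:hardness} we force geodesics through a chain of subsurfaces, in which successive curves spell out longer and longer truth assignments.

\subsection{Set-up}

The surface $S$ is connected, oriented and of finite type, with $\xi \geq 2$.
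Mapping classes preserve orientation and may permute punctures.
Curves are simple, essential and non-peripheral, and a multicurve has no parallel components.
We write $\iota$ for geometric intersection number.
For $x$ and $y$ in minimal position, $\partial N(x \cup y)$ is the multicurve determined by the boundary of a regular neighbourhood of their union.
It is empty exactly when $x$ and $y$ fill.
Logarithms are to base two.
Implied constants are universal, except in Section~\ref{sec:geodesics}.

Let $Y$ be an essential connected subsurface other than a pair of pants.
A multicurve \emph{cuts} $Y$ if its subsurface projection to $\calC(Y)$ is non-empty, and $d_Y(x,y)$ is the diameter of the union of the projections of $x$ and $y$ \cite[Section~2]{MMII}.
We use two standard facts.
\begin{enumerate}[(P1)]
\item If $x$ and $y$ are disjoint and cut $Y$ then $d_Y(x,y) \leq 4$.
If $Y$ is not an annulus, then essential arcs or non-peripheral curves of $Y$ that meet $k$ times have projections at distance $O(k+1)$ \cite{Hempel, MMII}.
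\item There is an explicit $\epsilon \in (0,1]$, with $1/\epsilon = O(\xi^2)$, such that every pseudo-Anosov map of every such $Y$ has asymptotic translation length at least $\epsilon$ on $\calC(Y)$.
This is \cite[Theorem~5.1]{GT}; see \cite[Section~2.2]{MangahasGrowth} when $\calC(Y)$ is the Farey graph.
\end{enumerate}

\subsection{Complexity}
\label{sub:complexity}

We count bit operations on a random-access machine, and multiply $n$--bit integers in time $O(n \log n)$ \cite{HH}.

We use the coordinates of \cite{BS}, which follow Dynnikov \cite{Dynnikov}.
Let $\Delta$ consist of a standard pants decomposition $P$ of $S$, a dual curve for each cuff, and the image of each dual curve under the twist about its cuff.
A curve $c$ is determined by the vector $(\iota(\delta, c))_{\delta \in \Delta}$.
A mapping class $f$ is recorded by the matrix $(\iota(\delta, f(\delta')))_{\delta, \delta' \in \Delta}$, which determines its action on curves.
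The \emph{complexities} are
\[ \|c\| = \log(2 + \iota(\Delta, c)) \quad \text{and} \quad \|f\| = \log(2 + \iota(\Delta, f(\Delta))), \]
where $\iota$ is extended additively.
Multicurves are lists of curves.
An input mapping class may be given as a product, and its complexity is then the sum of those of the factors.
A word of length $n$ in the usual twists and half-twists has complexity $O(n \log \xi)$.

\begin{theorem}[{\cite[Theorem~1.2]{BS}}]
\label{thrm:intersection}
The intersection number of two curves of complexity at most $n$ can be computed in time $\poly(\xi) \, n \log^2 n$. \qed
\end{theorem}

Call an algorithm \emph{fast} if, on inputs of complexity $n$, it runs in time $\poly(\xi) \, n \log^3 n$ and its output has complexity $\poly(\xi) \, n$.
An algorithm with a bounded number of stages, each making $\poly(\xi)$ independent calls to fast algorithms, is again fast.

\begin{lemma}
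\label{lem:arithmetic}
There are fast algorithms to multiply out a product of mapping classes, to apply a mapping class or its inverse to a curve, and to compute the twist $T_c^q$ from a curve $c$ with $\|c\| = O(\log \xi)$, the twist $T_c$, and an integer $q$ in binary.
\end{lemma}

\begin{proof}
The first two are as in \cite{BS}.
The complementary regions of $\Delta$ are discs with at most one puncture, so $\iota(c,c') \leq 2 \iota(c, \Delta) \iota(c', \Delta)$.
Hence $\|f(c)\| \leq \|f\| + \|c\| + 1$ and $\|fg\| \leq \|f\| + \|g\| + 1$.
Inversion transposes the matrix, and $\iota(\delta, f(c)) = \iota(f^{-1}(\delta), c)$.
So images and products of two factors are computed by Theorem~\ref{thrm:intersection}.
Longer products are computed along a balanced binary tree.

The function $q \mapsto \iota(\delta, T_c^q(\delta'))$ is convex, being a limit of rescaled hyperbolic lengths along twist paths \cite{Kerckhoff}.
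It differs from $|q| \, \iota(\delta, c) \iota(\delta', c)$ by at most $\iota(\delta, \delta')$ \cite[Proposition~3.4]{FM}.
On each half-line the difference is a bounded convex sequence of integers, so it is constant once $|q| \geq 2 \iota(\delta, \delta')$.
We may therefore extrapolate from a few small values of $q$.
\end{proof}

Fix a triangulation of $S$ with $O(\xi)$ triangles whose $1$--skeleton contains $\Delta$.
A \emph{drawing} is a graph in $S$, given as a subcomplex of a subdivision of this triangulation.
It is \emph{small} if the subdivision has size $\poly(\xi)$.
Elementary operations on small drawings take time $\poly(\xi)$.
These include taking boundaries of neighbourhoods, performing a Dehn twist, and computing coordinates by removing bigons.

\begin{lemma}
\label{lem:normalise}
Given a drawing of a graph $\Theta$ with $O(\xi)$ vertices and edges, we can find in polynomial time a mapping class $g$ and a small drawing of $g^{-1}(\Theta)$.
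The bound on the size of the new drawing does not depend on the size of the old one.
\end{lemma}

\begin{proof}
The classification of surfaces is effective: a piecewise-linear homeomorphism between homeomorphic triangulated surfaces can be built in polynomial time, by cutting both to a canonical polygon \cite{LPVV, VY}.
Read off the ribbon structure of $\Theta$ and the topology of its complementary regions.
From these build a model $(S', \Theta')$ of the pair $(S, \Theta)$ with $O(\xi)$ triangles.
Construct a homeomorphism $u \colon (S', \Theta') \to (S, \Theta)$ region by region.
Construct a second homeomorphism $v \colon S' \to S$ using only the model and the fixed triangulation.
Choose both to preserve orientation, and return $g = u v^{-1}$ and $v(\Theta')$.
\end{proof}

\section{Band systems}

This section describes Rauzy induction \cite{Rauzy} for a multicurve and shows how to run it in quasi-linear time (Algorithm~\ref{alg:rounds}).
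Grouping the moves into rounds is due to Zorich \cite{Zorich}, and similar accelerations underlie \cite{AHT, DW, EN}.
The divide-and-conquer scheme is that of the half-GCD algorithm \cite{Schoenhage}, which Bell and Schleimer adapted to train tracks \cite{BS}.
We give a complete version because we need access to the intermediate stages.

\subsection{Moves}

Let $b$ be a multicurve.
Take an ordered list of disjoint oriented arcs, the \emph{bases}, each of which meets $b$ and is transverse to it.
They cut $b$ into arcs, the \emph{strands}, and possibly some closed components.
A \emph{band} is a set of parallel strands.
More precisely, its strands are vertical lines in a rectangle whose horizontal sides, the \emph{ends}, lie along bases, and whose interior is embedded and misses the bases and the rest of $b$.
The \emph{width} $w_\alpha$ of a band $\alpha$ is its number of strands.

\begin{definition}
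A \emph{band system} is a choice of bases and a partition of the strands into bands.
Its \emph{pattern} records the order of the ends along each side of each base.
Its \emph{spine} is the embedded graph with a vertex for each base, an edge for each band, and a loop for each closed component.
\end{definition}

Let $P'$ be a small pants decomposition with small dual curves.
The Dehn--Thurston coordinates of $b$ with respect to $P'$ are given by fixed piecewise-linear formulae in its intersection numbers with the cuffs, the dual curves and their twists \cite[Expos\'e~6, Appendix~C]{FLP} \cite[Addendum]{PH}.
So they can be computed by Theorem~\ref{thrm:intersection}.
They present $b$ in minimal position with $P'$, with at most three families of parallel arcs in each pair of pants.
Cut each cuff that meets $b$ at one point, and allow up to two further cuts.
Each cut splits at most two bands.
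We obtain a \emph{standard} band system with at most
\[ \kappa = 9 \xi \]
bands.
Its spine is the image of a small drawing under a known product of powers of twists about the cuffs.

Now consider the last point of $b$ on the last base, and let $\alpha$ and $\beta$ be the bands on its two sides.
A \emph{move} shortens this base as follows.
\begin{itemize}
\item If $w_\alpha > w_\beta$ then delete the part of the base containing its last $w_\beta$ points.
Each strand of $\beta$ is prolonged by a strand of $\alpha$, and $w_\alpha$ decreases by $w_\beta$.
We say that $\alpha$ \emph{wins} and $\beta$ \emph{loses}.
In the spine, an end of $\beta$ slides along $\alpha$.
\item If $\alpha \neq \beta$ and $w_\alpha = w_\beta$ then do the same. Now $\alpha$ disappears.
\item If $\alpha = \beta$ then this band closes up to parallel components of $b$, so it has width one. Delete the last point, creating a closed component.
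\end{itemize}
A base that no longer meets $b$ is discarded.
Moves of the last two kinds are \emph{singular}, and there are at most $\kappa$ of them.
The \emph{induction} performs moves until no base is left.

A \emph{round} is a maximal sequence of consecutive non-singular moves with the same winner $\alpha$.
Note that the end of $\alpha$ stays last on its side of the base throughout.
Suppose that the other end of $\alpha$ lies on the opposite side of the same base.
Then the moves cyclically permute the ends that come after it.
If these have total width $s$, the round consists of $q = \lceil w_\alpha / s \rceil - 1$ full cycles and fewer than $2\kappa$ further moves.
Each full cycle changes the spine by the same Dehn twist about the loop $\alpha$.
In every other case each move takes an end away from the opposite side of the base, so the round has at most $2 \kappa$ moves.
Thus a round can be performed with $\poly(\kappa)$ arithmetic operations.

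\subsection{Acceleration}

Non-singular moves make sense for any pattern and any vector $w$ of positive integers, even if the two sides of a base have different total widths.
In this generality we say that the process \emph{halts} when the next move would be singular or a side of the last base is empty.
The \emph{drop} of a sequence of rounds is the decrease in $\sum_\alpha \log w_\alpha$.

\begin{lemma}
\label{lem:drop}
Any $\kappa + 1$ consecutive rounds have drop at least one.
A round with $m$ moves has drop at least $\log(m / 2\kappa)$.
\end{lemma}

\begin{proof}
Let the winners be $\alpha_0, \ldots, \alpha_\kappa$, and let $w$ and $w'$ be the initial and final vectors.
At some point $\alpha_{i+1}$ beats $\alpha_i$, so $w_{\alpha_{i+1}} \geq w'_{\alpha_{i+1}} + w'_{\alpha_i}$.
If the drop is less than one then $w_{\alpha_{i+1}} < 2 w'_{\alpha_{i+1}}$.
Hence $w'_{\alpha_0} < \cdots < w'_{\alpha_\kappa}$, which needs more than $\kappa$ bands.

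A round with $q \geq 1$ full cycles has $m \leq 2\kappa(q+1)$.
Its winner has final width $w'_\alpha \leq s$ and initial width at least $w'_\alpha + qs \geq (q+1) w'_\alpha$.
Any other round has $m \leq 2 \kappa$.
\end{proof}

A round with $m$ moves acts on $w$ by an integer matrix with $\ell^\infty$ operator norm $m+1$.
By Lemma~\ref{lem:drop} there is an integer $C = O(\kappa \log \kappa)$ such that, for any sequence of rounds with drop at most $k$, where $k \geq 1$, the product of these norms is at most $2^{Ck}$.

\begin{lemma}
\label{lem:truncate}
Given $w$ and an integer $k \geq 1$, we can compute with $\poly(\kappa)$ arithmetic operations a positive integer vector $\bar{w}$, whose entries have $O(\kappa C k)$ bits, with the following property.
If the first $j$ rounds for one of $w$ and $\bar{w}$ have drop at most $k$, then the first $j-1$ of them are also the first $j-1$ rounds for the other.
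Their drops for the two vectors differ by less than one.
\end{lemma}

\begin{proof}
Let $L = (C+1)k + \lceil \log \kappa \rceil + 6$.
Sort the entries of $w$ and break them into clusters wherever the ratio of consecutive entries exceeds $2^L$.
Treat the clusters in increasing order, multiplying each by a power of two and rounding down.
Use the least power, possibly negative, that makes its entries at least $2^L$ and at least $2^L$ times every entry already produced.
The result is $\bar{w}$.

Fix a band $\alpha$ and let $\lambda$ be the multiplier of its cluster.
For every $\beta$ in this cluster or a lower one we have $|\bar{w}_\beta - \lambda w_\beta| \leq 2^{1-L} \bar{w}_\alpha$.
During the given rounds no entry shrinks by more than a factor of $2^k$, so no band beats a band of a higher cluster.
Perform the subtractions of any initial segment of these rounds on both vectors.
The results $w'$ and $\bar{w}'$ satisfy
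\[ |\bar{w}'_\alpha - \lambda w'_\alpha| \leq 2^{Ck+1-L} \bar{w}_\alpha. \]
One of $\bar{w}'_\alpha$ and $\lambda w'_\alpha$ is at least $2^{-k} \bar{w}_\alpha$, so the other agrees with it up to a relative error of $1/(32\kappa)$.
This proves the claim about drops.
It also shows that all entries stay positive, so the same moves are made for both vectors.
The first $j-1$ rounds are maximal for both, as each is followed by a move with a different winner.
\end{proof}

\begin{algorithm}[ht]
\caption{Rounds with bounded drop}
\label{alg:rounds}
\begin{algorithmic}
\Require{A pattern, a positive integer vector $w$ and an integer $k \geq 1$.}
\Ensure{The longest initial sequence of rounds with drop at most $k$, and its matrix.
Return as soon as the process halts or the next round would take the total drop above $k$.}
\If{$k \geq 8$}
  \For{two passes}
    \State $\rho \gets k - (\text{drop so far})$
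    \State $k' \gets \min(\lfloor k/2 \rfloor, \lfloor \rho \rfloor - 1)$
    \If{$k' \geq 1$}
      \State $\bar{w} \gets$ the vector of Lemma~\ref{lem:truncate} for the current vector and $k'$
      \State Recurse on the current pattern, $\bar{w}$ and $k'$
      \State Apply all but the last of the returned rounds, using their matrix
      \State Perform three more rounds, one at a time
    \EndIf
  \EndFor
\EndIf
\State Perform rounds one at a time
\end{algorithmic}
\end{algorithm}

\begin{proposition}
\label{prop:rounds}
If the entries of $w$ have $O(\kappa C k)$ bits then Algorithm~\ref{alg:rounds} returns its stated output in time $\poly(\kappa) \, k \log^2(k+1)$.
\end{proposition}

\begin{proof}
Suppose that a recursive call returns $j$ rounds.
By Lemma~\ref{lem:truncate}, those that we apply are rounds for the current vector and have drop less than $k' + 1 \leq \rho$.
So the output is correct.

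If the pass is completed then it performs at least $j+2$ rounds.
Their drop exceeds $k'-1$, since otherwise the lemma would give $j+1$ rounds for $\bar{w}$ with drop at most $k'$.
It follows that the drop after both passes exceeds $k-3$.
By Lemma~\ref{lem:drop} the last line then performs $O(\kappa)$ rounds, as it does when $k < 8$.

Drops are compared with integers by multiplying entries together.
So the running time satisfies $T(k) \leq 2 T(\lfloor k/2 \rfloor) + \poly(\kappa) \, k \log k$, which gives the bound.
\end{proof}

\subsection{Changing coordinates}

A \emph{step} of the induction is a round or a singular move.

\begin{proposition}
\label{prop:induction}
Given a standard band system for $b$, there is a fast algorithm that computes all steps of the induction, small drawings $\Theta_0, \ldots, \Theta_r$, and mapping classes $g_0, \ldots, g_r$, such that the spine after $j$ steps is $g_0 \cdots g_j(\Theta_j)$.
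For $j \geq 1$ we have $g_j = T_c^{q} g$ for some small curve $c$, integer $q$ and class $g$ of complexity $O(\log \xi)$.
We may include in the spine any cuffs that have not yet been shortened.
\end{proposition}

\begin{proof}
Between singular moves use Algorithm~\ref{alg:rounds}, with $k = 1 + \lceil \sum \log w_\alpha \rceil$.
By Lemma~\ref{lem:drop}, the number of steps is $\poly(\xi) \|b\|$, and so is the sum of $\log m$ over all rounds, where $m$ is the number of moves.

We obtain $g_0$ and $\Theta_0$ by applying Lemma~\ref{lem:normalise} to the untwisted initial spine.
A step replaces $\Theta_{j-1}$ by $T_c^q(\Theta)$, where $|q|$ is the number of full cycles and $c$ is the loop of the winner if $q \neq 0$.
Here $\Theta$ is obtained from $\Theta_{j-1}$ by at most $2\kappa$ slides along one edge, or by a singular move.
Unshortened cuffs are not affected.
Apply Lemma~\ref{lem:normalise} to write $\Theta = g(\Theta_j)$, and compute $g_j = T_c^q g$ by Lemma~\ref{lem:arithmetic}.
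Then $\|g_j\| = O(\log(|q|+1) + \log \xi)$, so $\sum \|g_j\| \leq \poly(\xi) \|b\|$.
\end{proof}

\begin{definition}
Let $J$ be an arc of $P$ and consider the strands of $b$ for the single base $J$.
The \emph{return curves} of $J$ are the essential non-peripheral boundary components of the neighbourhoods $N(J \cup u \cup u')$, where $u$ and $u'$ are strands, possibly equal.
\end{definition}

These are close relatives of bicorn curves \cite{PS}.

\begin{corollary}
\label{cor:tools}
There are fast algorithms for the following tasks.
\begin{enumerate}[(1)]
\item Given a multicurve $x$, find $g$ and a small pants decomposition containing $g^{-1}(x)$, with small dual curves.
\item Given multicurves $x$ and $y$, find $g$ and a small drawing whose image under $g$ consists of $x$, the components of $y$ missing $x$, and arcs representing all parallelism classes of arcs of $y - x$.
Hence find $\partial N(x \cup y)$.
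\item Given $b$ and a subarc $J$ of a base of its standard band system on $P$, list the $O(\xi^2)$ return curves of $J$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), run the induction for $x$ to the end, when the spine is $x$ itself, and multiply out $g = g_0 \cdots g_r$.
Add the remaining cuffs and the dual curves in the model surface of Lemma~\ref{lem:normalise}.

For (2), use (1) to assume that $x$ is part of a small pants decomposition.
Order the bases for $y$ so that those on $x$ come first, and stop the induction when only these remain.
The spine, with $x$ included, is the required graph.
Read off $\partial N(x \cup y)$ in the drawing and map it back.

For (3), cut at the endpoints of $J$, put $J$ first, and stop when only $J$ remains.
The return curves come from the subgraphs of the spine with one or two edges.
\end{proof}

\section{Active subsurfaces}

We now extract from the induction a short list of curves that detects the subsurfaces we care about.

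Let $b$ be a multicurve and run the induction on its standard band system on $P$, with one cut in each cuff that meets $b$.
A \emph{stage} is the band system after some number of moves.
The \emph{height} of a strand is the number of arcs into which $P$ cuts it.
All strands of a band $\alpha$ have the same height $h_\alpha$.
Indeed, $P$ crosses the interior of the band in $h_\alpha - 1$ disjoint horizontal arcs, which we call \emph{rungs}.
Initially $h_\alpha = 1$, and a move adds the height of the winner to that of the loser.

Bands keep their names from one stage to the next.
So $w_\alpha$ never increases and $h_\alpha$ never decreases.
Comparing the same band at two stages, each later strand contains an earlier strand, and each earlier rung contains a later rung.

\begin{definition}
A band $\alpha$ is \emph{critical} at the last stage at which it is present with $w_\alpha > h_\alpha$, and at the first stage at which it is present with $w_\alpha \leq h_\alpha$.
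The \emph{candidates} of $b$ are the return curves of the ends of the critical bands.
\end{definition}

\begin{lemma}
\label{lem:list}
There are $O(\xi^3)$ candidates, and a fast algorithm lists them.
\end{lemma}

\begin{proof}
Let $n = \|b\|$.
The widths and heights after a given number of steps can be found in time $\poly(\xi) \, n \log^2 n$, by multiplying the matrices of the steps along a balanced tree.
As $w_\alpha - h_\alpha$ is monotone, a binary search finds the step in which it stops being positive.
Within a round the widths and heights are affine in the number of full cycles.
So a division and $O(\kappa)$ moves locate the critical stages.
The positions of the ends on the bases are sums of widths.
Now apply Corollary~\ref{cor:tools}(3).
\end{proof}

In the next statement, parallel components of $\partial Y$ are counted separately.

\begin{proposition}
\label{prop:candidates}
There is an explicit $K = O(\xi^2)$, with $K \geq 3$, such that the following holds.
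Let $Y$ be an essential connected subsurface, other than a pair of pants, with
\[ \iota(P, \partial Y) = \iota(b, \partial Y) > 0 \quad \text{and} \quad d_Y(P, b) \geq K. \]
If $Y$ is an annulus then its core is a candidate of $b$.
Otherwise some candidate of $b$ is a non-peripheral curve of $Y$.
\end{proposition}

We make two preparations for the proof.

First, order the points of $P \cap b$ along the bases, and let $J[t]$ be the initial part of the bases that ends just after the $t$--th point.
Consider the move that deletes this point.
A strand for $J[t]$ is either a strand of the stage before this move, or the union of two of these, in which case it is a strand of the stage after it.
Therefore:
\begin{equation}
\label{eq:two_stages}
\text{The strands for $J[t]$ lie in at most $2\kappa$ bands, taken from two stages.}
\end{equation}

Second, put $\partial Y$ in minimal position with both $P$ and $b$, avoiding $P \cap b$.
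A \emph{half-bigon} is a triangle with one side on each of $P$, $b$ and $\partial Y$.
Pushing $\partial Y$ across an innermost half-bigon preserves minimal position and moves one point of $P \cap b$ across $\partial Y$.
So we can remove all half-bigons from $Y$, or alternatively from its complement.
Suppose that $Z$ is a component of $S - \partial Y$ with no half-bigons.
Then, in the universal cover of $Z$, lifts of arcs of $P$ and $b$ that end on the same boundary line are disjoint.
This is the bigon criterion \cite[Section~1.2.4]{FM} in the double of $Z$.

\subsection{Annuli}

\begin{proof}[Proof of Proposition~\ref{prop:candidates} when $Y$ is an annulus]
Each of $P$ and $b$ crosses $Y$ in the same number $\nu > 0$ of arcs.
Remove all half-bigons from the complement of $Y$.
Take an arc of $P \cap Y$ and an arc of $b \cap Y$.
Their extensions to the annular cover cross at least $K-3$ times.

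At most one of these crossings lies on each side of $Y$.
To see this, lift to lines $A$ and $B$ crossing a strip $\tilde{Y}$ in the universal cover, and let $\gamma$ generate the stabiliser of the strip.
Let $\tilde{Z}$ be an adjacent component of the preimage of $S - Y$.
The lines $A$ and $\gamma^j B$ do not cross in $\tilde{Z}$.
If they cross beyond it then they leave $\tilde{Z}$ through the same boundary line.
This happens for at most one $j$, since $\langle \gamma \rangle$ acts freely on the boundary lines of $\tilde{Z}$ that do not bound $\tilde{Y}$.

So the two arcs cross at least $K-5$ times in $Y$.
As there are no bigons, we may view $Y$ as a flat cylinder in which the arcs of $P$ are vertical and those of $b$ are straight.
Divide it into $\xi+1$ equal subcylinders, and replace $Y$ by one that contains no cut point of $P$.
If $K$ is a large enough multiple of $\xi^2$, each arc of $P \cap Y$ still meets each arc of $b \cap Y$ at least $2\kappa+2$ times.

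Let $J$ be the first arc of $P \cap Y$ along the bases, and let the last point of $b$ on it be the $t$--th overall.
Following $b$ once around $Y$ joins the $i$--th point of $J$ to the $(i+\nu)$--th.
This gives at least $(2\kappa+1)\nu$ strands for $J[t]$, each of height $\nu$.
By \eqref{eq:two_stages}, at some stage some band $\alpha$ contains more than $\nu$ of them.
Then $w_\alpha > \nu = h_\alpha$, the ends of $\alpha$ lie on opposite sides of one base and are offset by $\nu$, and the loop $\alpha$ is isotopic to the core of $Y$.

If such a band takes part in a move then only $\nu$ points come after its other end.
Its opponent therefore has width at most $\nu$, and $\alpha$ wins.
Winning changes neither its height, its offset nor its loop.
So these properties persist until the last stage with $w_\alpha > h_\alpha$.
At that stage the two ends overlap, so a strand of $\alpha$ has both endpoints in the same end of $\alpha$.
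The corresponding return curve is the core of $Y$.
\end{proof}

\subsection{Other subsurfaces}

Now suppose that $Y$ is not an annulus.
Isotope it so that it contains no half-bigons and no component of $P$ or $b$ that is parallel to its boundary.
Let $\mu = \iota(P, \partial Y)$, so that each of $P \cap Y$ and $b \cap Y$ contains $\mu/2$ arcs.

\begin{lemma}
\label{lem:return}
Let $J \subseteq P \cap Y$ be an arc, and let $u$ and $u'$ be the strands for $J$ on the two sides of a point of $J \cap b$.
If $u$ and $u'$ lie in $Y$ then a return curve determined by one or both of them is a non-peripheral curve of $Y$.
\end{lemma}

\begin{proof}
Suppose first that one of them, say $u$, joins opposite sides of $J$.
Let $\gamma \in \pi_1(Y)$ be the loop formed by $u$ and $J$.
In the universal cover of $Y$ there are lifts $A$ and $B$ of components of $P \cap Y$ and $b \cap Y$ such that $B$ crosses $A$ and $\gamma A$ in the same direction.
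Minimal position gives $\gamma A \neq A$, so $\gamma \neq 1$.

Assume that $\gamma$ is peripheral, and view it as a parabolic isometry by collapsing the boundary of $Y$ to cusps.
If $A$ does not end at the fixed point of $\gamma$ then $A$ and $\gamma A$ cut off disjoint half-planes $H$ and $\gamma H$.
The line $B$ leaves one and enters the other, so it crosses $A$ and $\gamma A$ in opposite directions.
Hence $A$ ends at the fixed point.
The same argument applies to $B$.
Indeed $A$ crosses $B$ and $\gamma^{-1} B$ in the same direction, and these are distinct because no component of $b$ is peripheral in $Y$.
So $A$ and $B$ cross and end on the same boundary line, which contradicts the absence of half-bigons.

Otherwise $u$ has both endpoints on one side of $J$ and $u'$ has both on the other.
Then $N(J \cup u \cup u')$ is a pair of pants.
Two of its boundary components consist of an arc of $P$ and an arc of $b$, so they are homotopically non-trivial by minimal position.
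The third can be drawn to run along $u$ and $u'$, crossing $J$ between them.
Its arcs in $S - P$ are parallel to arcs of $b - P$, so it forms no bigon with $P$ and is also non-trivial.
If all three were peripheral in $Y$ then $Y$ would be a pair of pants.
\end{proof}

\begin{lemma}
\label{lem:large_band}
At some stage, some band has height greater than $2\mu$ and has more than $2\mu$ strands that lie in $Y$.
\end{lemma}

\begin{proof}
Suppose not, and let $N = 21 \kappa \mu$.
By (P1) and the choice of $K$, each component of $P \cap Y$ meets each arc of $b \cap Y$ more than $42\kappa$ times, and so contains more than $N$ points of $b$.
Choose $t$ minimal such that $J[t]$ contains $N$ points of $b \cap Y$.
These points lie on at most two arcs of $J[t] \cap Y$.
(Two may be needed when a cut point lies in $Y$.)

Call a strand for $J[t]$ with an endpoint in $Y$ \emph{bad} if it leaves $Y$ or has height greater than $2\mu$.
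At most $\mu$ strands meet $\partial Y$.
By \eqref{eq:two_stages} and our assumption, at most $4\kappa\mu$ strands lie in $Y$ and have height greater than $2\mu$.
So at most $5\kappa\mu$ strands are bad.

Orient $b$ and follow it for four strands from each of the $N$ points.
A given strand is the first bad one encountered for at most four starting points.
As $N > 20\kappa\mu$, one of these paths has no bad strand.
It lies in $Y$ and has total height at most $8\mu$.

If the five points of $J[t]$ on this path are not distinct, let $x$ be the component of $b$ that it traverses.
Otherwise three of them lie on the same arc $J$ of $J[t] \cap Y$, so the path contains two consecutive strands for $J$.
In this case let $x$ be the curve given by Lemma~\ref{lem:return}.
Either way, $x$ is a non-peripheral curve of $Y$ which crosses $P$ at most $16\mu+2$ times and $b$ at most $2N$ times.
By averaging, $x$ meets some arc of $P \cap Y$ and some arc of $b \cap Y$ only $O(\kappa)$ times.
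Then (P1) gives $d_Y(P,b) = O(\kappa)$, contrary to the choice of $K$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:candidates} when $Y$ is not an annulus]
At most $\mu$ rungs of a band meet $\partial Y$.
So if a band of height greater than $2\mu$ has a strand in $Y$ then it also has a rung in $Y$.

Let $\alpha$ be the band of Lemma~\ref{lem:large_band}.
If $w_\alpha > h_\alpha$, go forward to the last stage at which this inequality holds.
There $w_\alpha > h_\alpha > 2\mu$, and $\alpha$ still has a rung in $Y$.
If $w_\alpha \leq h_\alpha$, go back to the first stage at which this inequality holds.
There $h_\alpha \geq w_\alpha > 2\mu$, and $\alpha$ has a strand in $Y$, hence also a rung.

In both cases a critical band has a rung $J \subseteq Y$ containing more than $2\mu$ points of $b$.
At most $\mu$ strands for $J$ leave $Y$, and they have at most $2\mu$ endpoints.
So Lemma~\ref{lem:return} applies, and some return curve of $J$ is non-peripheral in $Y$.
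Finally, sliding along the band gives an isotopy of $S$ that preserves $b$ and takes $J$ to an end of the band.
Hence this return curve is a candidate.
\end{proof}

\section{Canonical curve systems}

We use the candidates to prove Theorem~\ref{thrm:canonical} (Algorithm~\ref{alg:canonical}).

Call a curve \emph{periodic} if it is fixed by a positive power of $f$.
Recall that $\sigma(f)$ consists of the periodic curves that intersect no periodic curve, and that the first return map of $f$ to each \emph{piece}, that is, each component of $S - \sigma(f)$, is periodic or pseudo-Anosov \cite{BLM}.
So a curve is periodic exactly when it belongs to $\sigma(f)$ or lies in a periodic piece.

The least power of $f$ that preserves every piece can be superpolynomial in $\xi$, so we treat the pieces separately.
Let $E = 42 |\chi(S)|$.
A periodic map of a piece $Z$ has order at most $42|\chi(Z)|$ by Hurwitz's bound, and the orbit of $Z$ has at most $|\chi(S)| / |\chi(Z)|$ members.
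So on each periodic piece some $f^e$ with $1 \leq e \leq E$ is the identity.
Hence every periodic curve has period at most $E$, and there is a fast test for periodicity.
Let $M = \lceil K / \epsilon \rceil$, with $\epsilon$ as in (P2).

The use of $\partial N(x \cup g(x))$ below to produce invariant curves is taken from \cite[Section~5]{BW}.

\begin{proposition}
\label{prop:found}
Let $m$ be a component of $\sigma(f)$ that is not a cuff of $P$.
Then there are $1 \leq e \leq E^2$ and a candidate $x$ of $g(P)$, where $g = f^{eM}$, such that $m = x$ or $m \subseteq \partial N(x \cup g(x))$.
\end{proposition}

\begin{proof}
If $m$ bounds a pseudo-Anosov piece, let $Y$ be this piece and let $e$ be its period.
Then $f^e$ has translation length at least $\epsilon$ on $\calC(Y)$.

Otherwise let $Y$ be an annulus about $m$, and choose $e \leq E^2$ such that $f^e$ is the identity on the pieces on both sides of $m$.
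Take a curve $c$ that intersects $m$ and no other component of $\sigma(f)$.
There is an integer $q$ such that $f^{ek}(c) = T_m^{qk}(c)$ for all $k$, and $q \neq 0$ since $c$ is not periodic.
So $f^e$ has translation length $|q| \geq 1$ on $\calC(Y)$ \cite[Section~2.4]{MMII}.

In both cases $\iota(P, \partial Y) > 0$, because $m$ is not a cuff.
As $g$ preserves $Y$ we have $\iota(g(P), \partial Y) = \iota(P, \partial Y)$.
Also $g$ moves every vertex of $\calC(Y)$ a distance of at least $K$.
So Proposition~\ref{prop:candidates} applies to $b = g(P)$.
If $Y$ is an annulus then $m$ is a candidate.
If not, some candidate $x$ is non-peripheral in $Y$.
Then $d_Y(x, g(x)) \geq 3$, so $x$ and $g(x)$ fill $Y$, and $m \subseteq \partial N(x \cup g(x))$.
\end{proof}

\begin{algorithm}[ht]
\caption{Canonical curve system}
\label{alg:canonical}
\begin{algorithmic}
\Require{A surface $S$ and a mapping class $f$.}
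\Ensure{$\sigma(f)$.}
\State $X \gets P$
\For{$e \gets 1, \ldots, E^2$}
  \State $g \gets f^{eM}$
  \For{each candidate $x$ of $g(P)$} \Comment{Lemma~\ref{lem:list}.}
    \State Add $x$ and the components of $\partial N(x \cup g(x))$ to $X$
  \EndFor
\EndFor
\State $\Gamma \gets$ a maximal set of pairwise disjoint periodic curves in $X$
\For{each $m \in \Gamma$} \Comment{Corollary~\ref{cor:tools}(1).}
  \State $m^* \gets$ a curve that intersects $m$ and no other curve of $\Gamma$
\EndFor
\State \Return $\{ m \in \Gamma : m^* \text{ is not periodic} \}$
\end{algorithmic}
\end{algorithm}

\begin{corollary}
Algorithm~\ref{alg:canonical} is fast and returns $\sigma(f)$.
\end{corollary}

\begin{proof}
The algorithm has a bounded number of stages, each making $\poly(\xi)$ calls to the fast algorithms of Lemma~\ref{lem:arithmetic}, Corollary~\ref{cor:tools} and Lemma~\ref{lem:list}.
So it is fast.

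By Proposition~\ref{prop:found} we have $\sigma(f) \subseteq X$.
The components of $\sigma(f)$ miss all periodic curves, so $\sigma(f) \subseteq \Gamma$.
If $m \in \sigma(f)$ then $m^*$ is not periodic.
If $m \in \Gamma - \sigma(f)$ then $m$ is non-peripheral in a periodic piece.
The curve $m^*$ intersects $m$ and misses $\sigma(f)$, so it lies in the same piece and is periodic.
\end{proof}

If $\sigma(f) \neq \emptyset$ then $f$ is reducible and of infinite order.
If $\sigma(f) = \emptyset$ then $f$ is periodic or pseudo-Anosov, according to whether or not a cuff of $P$ is periodic.
This proves Theorem~\ref{thrm:canonical}.

\section{Geodesics}
\label{sec:geodesics}

This section proves Theorem~\ref{thrm:geodesic}.
The surface is now fixed, and constants may depend on it.

\subsection{Tight paths}

A \emph{multipath} is a sequence of multicurves $a_0, \ldots, a_l$ in which consecutive terms are disjoint and have no common component.
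It is a \emph{tight path} if $a_i = \partial N(a_{i-1} \cup a_{i+1})$ for $0 < i < l$, and terms at least three places apart fill.
Any two curves $a$ and $b$ are joined by a \emph{tight geodesic}, that is, a tight path of length $d_S(a,b)$ \cite[Lemma~4.5]{MMII}.
We need two results of Webb.

\begin{theorem}[{\cite[Lemmas~4.1 and~4.6]{WebbTight}}]
\label{thrm:first_term}
Let $a_0, \ldots, a_l$ be a tight path with $l \geq 3$.
There is a sequence of at most $l$ filling multiarcs of $S - a_0$, consecutive ones being disjoint, which starts with the arcs of $a_l - a_0$ and ends with a multiarc containing some $m$ with $a_1 = \partial N(a_0 \cup m)$.
Each filling multiarc is disjoint from only boundedly many others. \qed
\end{theorem}

\begin{theorem}[{\cite[Theorem~5.7]{WebbTight}, in the form \cite[Theorem~3.11]{BW}}]
\label{thrm:neighbourhood}
For every $K'$ there is an $L$ with the following property.
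If $U \subseteq \calC(S)$ is $K'$--quasiconvex and contains $a$ and $b$, then every term of a tight geodesic from $a$ to $b$ lies on a tight path of length at most $L$ between two curves of $U$. \qed
\end{theorem}

\begin{lemma}
\label{lem:tight}
For fixed $l$, the boundedly many tight paths of length $l$ between multicurves $x$ and $y$ can be listed by a fast algorithm.
In particular there is a fast test of whether two curves are at distance at most $l$.
\end{lemma}

\begin{proof}
Corollary~\ref{cor:tools}(2) handles $l \leq 2$, and lets us test whether a sequence is a tight path.
For $l \geq 3$ we may assume that $x$ and $y$ fill.
The same corollary gives a drawing of bounded size of $x$ and the arcs of $y - x$.
In this drawing we list, in bounded time, the possibilities for $a_1$ allowed by Theorem~\ref{thrm:first_term}.
We map these back and recurse on $a_1$, $y$ and $l-1$.
The recursion has bounded depth.
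\end{proof}

\subsection{A quasi-geodesic in local coordinates}

Let $n = \|a\| + \|b\|$.
By Lemma~\ref{lem:tight} we may assume that $a$ and $b$ fill.
Write $I = \iota(a,b)$.

Teichm\"uller geodesics project to unparametrised quasi-geodesics of $\calC(S)$ \cite{MMI}; see also \cite{Bowditch, RafiHyp}.
We use this in the following form.
For every $R$ there is a $Q$ such that, if $t_1 \geq t_2 \geq t_3 > 0$ and the curves $x_1, x_2, x_3$ satisfy
\begin{equation}
\label{eq:short}
\iota(x_j, a) \leq R I / t_j \quad \text{and} \quad \iota(x_j, b) \leq R t_j,
\end{equation}
then
\begin{equation}
\label{eq:reverse}
d_S(x_1, x_2) + d_S(x_2, x_3) \leq d_S(x_1, x_3) + Q.
\end{equation}
Indeed, \eqref{eq:short} says that $x_j$ has bounded length in the unit-area flat metric with foliations $(t_j/I) \, a$ and $b / t_j$.

\begin{lemma}
\label{lem:path}
There are a constant $Q \geq 1$ and a fast algorithm that computes classes $g_0, \ldots, g_r$ and curves $c_0, \ldots, c_r$ of bounded complexity with the following properties.
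The curves $u_j = g_0 \cdots g_j(c_j)$ run from $u_0 = a$ to $u_r = b$, consecutive ones are at distance at most $Q$, and \eqref{eq:reverse} holds for $u_i, u_j, u_k$ whenever $i \leq j \leq k$.
Moreover $\sum \|g_j\| = O(n)$.
\end{lemma}

\begin{proof}
As in Corollary~\ref{cor:tools}(2), make $a$ a cuff and run the induction for $b$ until only the base on $a$ is left.
Absorb all of this into $g_0$.
Let $g_1, \ldots, g_r$ come from the remaining steps, as in Proposition~\ref{prop:induction}.
The first spine includes $a$ and the last spine is $b$, which determines $c_0$ and $c_r$.
Let every other $c_j$ be one fixed curve.
For $j \geq 1$ we have $g_j = T_c^q g$ with $c$ and $g$ of bounded complexity.
Since $T_c$ fixes $c$, the distance $d_S(u_{j-1}, u_j)$ is bounded.

Suppose that after $j < r$ steps the base contains $t_j$ points.
On each side of it there is an end of a band of width at least $t_j / 2\kappa$.
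Each strand of such a band is cut by $a$ into at most $2\kappa I / t_j$ arcs.
If one of these two bands joins opposite sides of the base, let $x_j$ be its loop.
Otherwise let $x_j$ be the embedded loop that runs once along each.
As in Lemma~\ref{lem:return}, the loop $x_j$ crosses $a$ without forming a bigon, so it is a curve.
It satisfies \eqref{eq:short} with $R = 4\kappa$.
It is the image under $g_0 \cdots g_j$ of a curve of bounded complexity, so it is within a bounded distance of $u_j$.
Finally, $b$ satisfies \eqref{eq:short} with $t_r = 1$.
So \eqref{eq:reverse} holds for the $u_j$ after increasing $Q$.
\end{proof}

This sequence may stay in a bounded set for a long time, so we thin it out.

\begin{lemma}
\label{lem:thin}
In time $O(n \log^4 n)$ we can find a subsequence $a = v_0, \ldots, v_s = b$ of the $u_j$ such that, for all $k < k'$,
\[ Q \left( \left\lfloor \frac{k'-k}{2} \right\rfloor - 1 \right) \leq d_S(v_k, v_{k'}) \leq 4Q(k'-k). \]
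\end{lemma}

\begin{proof}
Call an interval $[i,j]$ \emph{long} if $d_S(u_i, u_j) > 4Q$.
We can test this by applying Lemma~\ref{lem:tight} to $c_i$ and $g_{i+1} \cdots g_j(c_j)$.
The cost is $O(\log^3 n)$ times $\|g_{i+1}\| + \cdots + \|g_j\|$.

We divide $[0,r]$ into blocks such that no block is long, but the union of any two adjacent blocks contains a long interval.
An interval of length one is a single block.
For a larger interval, bisect it and divide the two halves recursively.
Then merge the two blocks that meet at the midpoint, unless their union is long.
This preserves both properties.
The intervals tested at one depth of the recursion do not overlap, so the total cost is $O(n \log^4 n)$.

Let the $v_k$ correspond to the endpoints of the blocks.
The upper bound is clear.
Two applications of \eqref{eq:reverse} give $d_S(v_k, v_{k+2}) > 2Q$.
Further applications give $d_S(v_k, v_{k+2l}) \geq lQ$ and $d_S(v_k, v_{k+2l+1}) \geq (l-1)Q$.
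\end{proof}

\subsection{Distances and translation lengths}

\begin{proof}[Proof of Theorem~\ref{thrm:geodesic}]
Let $\phi_0 = g_0$, and let $\phi_k$ be the product of the $g_j$ in the block leading from $v_{k-1}$ to $v_k$.
Then $\sum \|\phi_k\| = O(n)$.
By the \emph{$k$--th coordinates} of a multicurve we mean the coordinates of its image under $(\phi_0 \cdots \phi_k)^{-1}$.
The $k$--th coordinates of $v_k$ are bounded.
We pass between the $k$--th and $k'$--th coordinates using only the classes $\phi_i$ with $i$ between $k$ and $k'$.

By Lemma~\ref{lem:thin} and the hyperbolicity of $\calC(S)$ \cite{MMI}, the set $\{v_0, \ldots, v_s\}$ is uniformly quasiconvex.
Let $L$ be given by Theorem~\ref{thrm:neighbourhood}.
Let $V_k$ be the set of multicurves on tight paths of length at most $L$ from $v_k$ to any $v_{k'}$.
By Lemma~\ref{lem:thin}, only indices with $|k - k'| = O(1)$ contribute.
So $V_k$ has bounded size, and we compute it in the $k$--th coordinates by Lemma~\ref{lem:tight}.

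Members of $V_k$ lie within $L$ of $v_k$.
So members of $V_k$ and $V_{k'}$ can be equal or disjoint only if $|k-k'| = O(1)$.
Using local coordinates again, we find all pairs and triples in $\bigcup V_k$ that form tight paths.
Each $\phi_k$ is involved in a bounded number of all these computations, so together they cost $O(n \log^3 n)$.

A breadth-first search on the $O(n)$ pairs now finds a shortest multipath from $a$ to $b$ in $\bigcup V_k$ whose consecutive triples are tight.
No multipath is shorter than $d_S(a,b)$, and by Theorem~\ref{thrm:neighbourhood} this length is attained.
So we have found a tight geodesic.
We return the classes $\phi_k$ and the local coordinates of its terms.
Lemma~\ref{lem:arithmetic} converts any one term to the original coordinates in time $O(n \log^3 n)$.

Finally, Bell and Webb show that there are integers $N$ and $D$, depending only on $S$, with the following property \cite[Section~4]{BW}.
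If $f$ has infinite order, $c$ is a curve, and $c'$ is a midpoint of a geodesic from $c$ to $f^N(c)$, then $\ell(f)$ is the multiple of $1/D$ nearest to $d_S(c', f^N(c'))/N$.
Take $c$ to be a cuff of $P$, so that $\|c'\| = O(n)$.
Then $\ell(f)$ is found with two calls to the algorithm above.
Classes of finite order have $\ell(f) = 0$ and are detected by Theorem~\ref{thrm:canonical}.
\end{proof}

\section{Hardness}

It remains to prove Theorem~\ref{thrm:hardness}.
We reduce from 3-SAT.
Fix a formula with variables $x_1, \ldots, x_s$, where $s \geq 2$, and let $r = s+2$.

\subsection{Necklaces}

A \emph{necklace} is a graph obtained from a cycle by replacing each edge with a non-empty set of parallel edges, called a \emph{bead}.
We define graphs $G_j$, for $j \in \ZZ / r\ZZ$, whose edges are labelled by partial truth assignments.
\begin{itemize}
\item $G_0$ is a single loop, with the empty label.
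\item For $1 \leq j \leq s$, the graph $G_j$ is the disjoint union of two necklaces with $j$ beads, one for each $v \in \{0,1\}$.
For $i < j$ the $i$--th bead has two edges, labelled $x_i = 0$ and $x_i = 1$.
The last bead has one edge, labelled $x_j = v$.
\item $G_{s+1}$ is a necklace with one bead for each clause.
This bead has an edge for each assignment to the variables of the clause that satisfies it.
\end{itemize}
An edge of $G_j$ and an edge of $G_{j+1}$ \emph{conflict} if their labels give some variable different values.

\begin{lemma}
\label{lem:sat}
The formula is satisfiable if and only if there are cycles $z_j \subseteq G_j$ such that, for all $j$, no edge of $z_j$ conflicts with an edge of $z_{j+1}$.
\end{lemma}

\begin{proof}
A satisfying assignment gives such cycles, made of edges that agree with it.
Conversely, $z_1$ assigns a value to $x_1$.
Suppose that $z_j$ uses one edge from each bead of a necklace, and so assigns values to $x_1, \ldots, x_j$.
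Then each bead of $G_{j+1}$ has at most one edge that does not conflict with $z_j$.
So $z_{j+1}$ must also use one edge from each bead of a necklace.
By induction $z_s$ gives a full assignment, and $z_{s+1}$ shows that it satisfies every clause.
\end{proof}

For each conflicting pair of edges, identify a new interior point of one with a new interior point of the other.
Give the resulting graph a ribbon structure in which the two edges cross at each such point, and let $N$ be its thickening.
Glue one connected surface $\Sigma$ of genus two to all boundary components of $N$.
This gives a closed surface $S$ of polynomial complexity, in which each component of $N$ is $\pi_1$--injective.

Let $W_j$ be the complement of a thin neighbourhood of $G_j$.
It is connected, since each of its points can be joined to $\Sigma$.
Let $\calC_j$ be the set of curves that do not cut $W_j$, that is, those that can be isotoped into this neighbourhood.
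Each is represented by a reduced closed walk in $G_j$.
Note that $\calC_0$ consists of a single curve $a$.

\begin{lemma}
\label{lem:curves}
The sets $\calC_j$ and $\calC_{j+1}$ are disjoint.
The formula is satisfiable if and only if there are curves $c_j \in \calC_j$ with $\iota(c_j, c_{j+1}) = 0$ for all $j$.
\end{lemma}

\begin{proof}
Reduced closed walks in $G_j$ and $G_{j+1}$ share no edge, so they are not freely homotopic in $N$.
As $\Sigma$ is not an annulus, they are not freely homotopic in $S$ either.

If two such walks use conflicting edges then they have lifts, to one component of the preimage of $N$ in the universal cover of $S$, that meet in a single point and cross there.
The endpoints of these lifts are linked, so the curves intersect.
Every reduced closed walk contains the edges of a cycle.
So curves $c_j$ as in the statement give cycles as in Lemma~\ref{lem:sat}.
Conversely, those cycles are themselves such curves.
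\end{proof}

\subsection{Forcing geodesics}

We now use large subsurface projections to force geodesics through copies of the sets $\calC_j$.
This technique is standard; see for example \cite{AT, BK, MangahasRecipe}.
It rests on two results.
\begin{enumerate}[(P1)]
\setcounter{enumi}{2}
\item There is a universal $B$ such that, if every vertex of a geodesic from $c$ to $c'$ cuts $Y$, then $d_Y(c,c') \leq B$ \cite[Theorem~3.1]{MMII} \cite{WebbBGI}.
\item Let $Y$ and $Z$ be non-annular.
Suppose that $\partial Y$ cuts $Z$, that $\partial Z$ cuts $Y$, and that $c$ cuts both.
If $d_Y(c, \partial Z) \geq 10$ then $d_Z(c, \partial Y) \leq 4$ \cite{Behrstock} \cite[Lemma~2.5]{MangahasGrowth}.
\end{enumerate}

Let $\psi_j$ be supported in $W_j$ and pseudo-Anosov there, with translation length at least $B+24$ on $\calC(W_j)$.
To construct it, identify $W_j$ with a standard surface as in Lemma~\ref{lem:normalise}, apply Penner's construction \cite{Penner} to a standard filling pair of multicurves, and take the power given by (P2).
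So $\psi_j$ is a product of polynomially many twists about small curves, and is found in polynomial time.
It fixes every curve of $\calC_j$.
Define
\[ f = \psi_1 \psi_2 \cdots \psi_r. \]

\begin{proposition}
\label{prop:reduction}
For all $k \geq 1$ we have $d_S(a, f^k(a)) = k \, d_S(a, f(a))$.
Moreover $d_S(a, f(a)) \geq r$, with equality if and only if the formula is satisfiable.
\end{proposition}

\begin{proof}
Define $F_j$ for $j \in \ZZ$ by $F_0 = 1$ and $F_j = F_{j-1} \psi_j$.
Let $Y_j = F_j(W_j)$ and $\calC'_j = F_j(\calC_j)$, so that $\calC'_{kr} = \{ f^k(a) \}$.
The class $F_j$ also takes $W_{j+1}$ to $Y_{j+1}$ and $\calC_{j+1}$ to $\calC'_{j+1}$.
So by Lemma~\ref{lem:curves} every curve of $\calC'_j$, and in particular $\partial Y_j$, cuts $Y_{j-1}$ and $Y_{j+1}$.
As $r \geq 4$, the graphs $G_{j-1}$ and $G_{j+1}$ are disjoint.
Hence, by (P1),
\[ d_{Y_j}(\partial Y_{j-1}, \partial Y_{j+1}) = d_{W_j}(\partial W_{j-1}, \psi_j(\partial W_{j+1})) \geq B + 20. \]

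We claim that if $c \in \calC'_i$ and $j > i$ then $c$ cuts $Y_j$ and $d_{Y_j}(c, \partial Y_{j-1}) \leq 4$.
This holds for $j = i+1$ because $c$ is disjoint from $\partial Y_i$.
If it holds for $j$ then $d_{Y_j}(c, \partial Y_{j+1}) \geq 16$.
So $c$ intersects $\partial Y_{j+1}$, and hence cuts $Y_{j+1}$.
Now (P4) gives the claim for $j+1$.
The symmetric statement holds for $j < i$.

It follows that the sets $\calC'_j$ are pairwise disjoint.
It also follows that if $i < j < i'$, $c \in \calC'_i$ and $c' \in \calC'_{i'}$ then $d_{Y_j}(c,c') \geq B+12$.
By (P3), every geodesic from $c$ to $c'$ then meets $\calC'_j$.
In particular $c$ and $c'$ are not adjacent.

So every geodesic from $a$ to $f^k(a)$ passes through $f^{k-1}(a)$, which gives the first assertion.
Every geodesic from $a$ to $f(a)$ meets each of $\calC'_0, \ldots, \calC'_r$, so it has length at least $r$.
If its length is $r$ then it has one vertex in each of these sets.
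They occur in order, since adjacent vertices have consecutive indices.
Thus equality holds exactly when there is a path of the form $F_0(c_0), \ldots, F_r(c_r)$ with $c_j \in \calC_j$.
As $\psi_{j+1}$ fixes $c_{j+1}$, we have
\[ \iota(F_j(c_j), F_{j+1}(c_{j+1})) = \iota(c_j, c_{j+1}). \]
Lemma~\ref{lem:curves} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrm:hardness}]
By Proposition~\ref{prop:reduction} we have $\ell(f) = d_S(a, f(a)) > 0$, so $f$ is pseudo-Anosov.
The number $\ell(f^k) = d_S(a, f^k(a))$ equals $kr$ if the formula is satisfiable, and is at least $kr + k$ if it is not.
For $k \leq \poly(\xi)$ we can compute $f^k$ and $f^k(a)$ in polynomial time by Lemma~\ref{lem:arithmetic}.
This proves all of the hardness statements.

To place the distance problem in \NP\ we bound the size of a tight geodesic $a = a_0, \ldots, a_l = b$, in the spirit of Shackleton \cite{Shackleton}.
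Let $n = \|a\| + \|b\|$, so that $l = O(n)$ \cite[Lemma~2.1]{Hempel}.
Realise all multicurves as hyperbolic geodesics, and measure a path by its number of crossings with $\Delta$.
An arc of $S - a_j$ that is disjoint from a filling multiarc lies in a polygon with at most one puncture.
So it is homotopic to a concatenation of $O(\xi)$ arcs of that multiarc and subarcs of $a_j$.
Likewise $\partial N(a_j \cup m)$ is made of $O(\xi)$ arcs of $m$ and subarcs of $a_j$.
Apply Theorem~\ref{thrm:first_term} to $a_j, \ldots, a_l$, or tightness directly if $j = l-2$.
This gives a universal $C'$ with
\[ \iota(a_{j+1}, \Delta) \leq (C' \xi)^{l+1} \big( \iota(a_j, \Delta) + \iota(b, \Delta) \big). \]
Hence $\|a_j\| = O(n^2 \log \xi)$ for all $j$.
The coordinates of one component of each $a_j$ form a certificate of polynomial size, which is verified using Theorem~\ref{thrm:intersection}.
\end{proof}

\begin{thebibliography}{99}

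\bibitem{AHT} I.~Agol, J.~Hass and W.~Thurston, The computational complexity of knot genus and spanning area, \emph{Trans. Amer. Math. Soc.} 358 (2006).
\bibitem{AT} T.~Aougab and S.~J.~Taylor, Pseudo-Anosovs optimizing the ratio of Teichm\"uller to curve graph translation length, arXiv:1510.00995.
\bibitem{BK} H.~Baik and C.~Kim, On translation lengths of pseudo-Anosov maps on the curve graph, arXiv:2212.09891.
\bibitem{Baroni} F.~Baroni, Uniformly polynomial-time classification of surface homeomorphisms, arXiv:2402.00231.
\bibitem{Behrstock} J.~Behrstock, Asymptotic geometry of the mapping class group and Teichm\"uller space, \emph{Geom. Topol.} 10 (2006).
\bibitem{BS} M.~C.~Bell and S.~Schleimer, The word problem for the mapping class group in quasi-linear time, arXiv:2511.02459.
\bibitem{BW} M.~C.~Bell and R.~C.~H.~Webb, Polynomial-time algorithms for the curve graph, arXiv:1609.09392.
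\bibitem{BLM} J.~S.~Birman, A.~Lubotzky and J.~McCarthy, Abelian and solvable subgroups of the mapping class groups, \emph{Duke Math. J.} 50 (1983).
\bibitem{Bowditch} B.~H.~Bowditch, Intersection numbers and the hyperbolicity of the curve complex, \emph{J. Reine Angew. Math.} 598 (2006).
\bibitem{Calvez} M.~Calvez, Fast Nielsen--Thurston classification of braids, \emph{Algebr. Geom. Topol.} 14 (2014).
\bibitem{Dynnikov} I.~Dynnikov, Counting intersections of normal curves, \emph{J. Algebra} 607 (2022).
\bibitem{DW} I.~Dynnikov and B.~Wiest, On the complexity of braids, \emph{J. Eur. Math. Soc.} 9 (2007).
\bibitem{EN} J.~Erickson and A.~Nayyeri, Tracing compressed curves in triangulated surfaces, \emph{Discrete Comput. Geom.} 49 (2013).
\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.
\bibitem{FLP} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Thurston's work on surfaces}, Princeton University Press, 2012.
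\bibitem{GT} V.~Gadre and C.-Y.~Tsai, Minimal pseudo-Anosov translation lengths on the complex of curves, \emph{Geom. Topol.} 15 (2011).
\bibitem{GW} J.~Gonz\'alez-Meneses and B.~Wiest, Reducible braids and Garside theory, \emph{Algebr. Geom. Topol.} 11 (2011).
\bibitem{HH} D.~Harvey and J.~van der Hoeven, Integer multiplication in time $O(n \log n)$, \emph{Ann. of Math.} 193 (2021).
\bibitem{Hempel} J.~Hempel, 3-manifolds as viewed from the curve complex, \emph{Topology} 40 (2001).
\bibitem{Kerckhoff} S.~P.~Kerckhoff, The Nielsen realization problem, \emph{Ann. of Math.} 117 (1983).
\bibitem{LPVV} F.~Lazarus, M.~Pocchiola, G.~Vegter and A.~Verroust, Computing a canonical polygonal schema of an orientable triangulated surface, \emph{Proc. 17th Symposium on Computational Geometry}, 2001.
\bibitem{MangahasGrowth} J.~Mangahas, Uniform uniform exponential growth of subgroups of the mapping class group, \emph{Geom. Funct. Anal.} 19 (2010).
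\bibitem{MangahasRecipe} J.~Mangahas, A recipe for short-word pseudo-Anosovs, \emph{Amer. J. Math.} 135 (2013).
\bibitem{MSTY} D.~Margalit, B.~Strenner, S.~J.~Taylor and S.~\"O.~Yurtta\c{s}, Quadratic-time computations for pseudo-Anosov mapping classes, arXiv:2408.07596.
\bibitem{MMI} H.~A.~Masur and Y.~N.~Minsky, Geometry of the complex of curves I: Hyperbolicity, \emph{Invent. Math.} 138 (1999).
\bibitem{MMII} H.~A.~Masur and Y.~N.~Minsky, Geometry of the complex of curves II: Hierarchical structure, \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem{MMS} H.~Masur, L.~Mosher and S.~Schleimer, On train-track splitting sequences, \emph{Duke Math. J.} 161 (2012).
\bibitem{Penner} R.~C.~Penner, A construction of pseudo-Anosov homeomorphisms, \emph{Trans. Amer. Math. Soc.} 310 (1988).
\bibitem{PH} R.~C.~Penner and J.~L.~Harer, \emph{Combinatorics of train tracks}, Princeton University Press, 1992.
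\bibitem{PS} P.~Przytycki and A.~Sisto, A note on acylindrical hyperbolicity of mapping class groups, in \emph{Hyperbolic geometry and geometric group theory}, Adv. Stud. Pure Math. 73, 2017.
\bibitem{RafiShort} K.~Rafi, A characterization of short curves of a Teichm\"uller geodesic, \emph{Geom. Topol.} 9 (2005).
\bibitem{RafiHyp} K.~Rafi, Hyperbolicity in Teichm\"uller space, \emph{Geom. Topol.} 18 (2014).
\bibitem{Rauzy} G.~Rauzy, \'Echanges d'intervalles et transformations induites, \emph{Acta Arith.} 34 (1979).
\bibitem{Schoenhage} A.~Sch\"onhage, Schnelle Berechnung von Kettenbruchentwicklungen, \emph{Acta Inform.} 1 (1971).
\bibitem{Shackleton} K.~J.~Shackleton, Tightness and computing distances in the curve complex, \emph{Geom. Dedicata} 160 (2012).
\bibitem{VY} G.~Vegter and C.~K.~Yap, Computational complexity of combinatorial surfaces, \emph{Proc. 6th Symposium on Computational Geometry}, 1990.
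\bibitem{WebbTight} R.~C.~H.~Webb, Combinatorics of tight geodesics and stable lengths, \emph{Trans. Amer. Math. Soc.} 367 (2015).
\bibitem{WebbBGI} R.~C.~H.~Webb, Uniform bounds for bounded geodesic image theorems, \emph{J. Reine Angew. Math.} 709 (2015).
\bibitem{Zorich} A.~Zorich, Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents, \emph{Ann. Inst. Fourier} 46 (1996).

\end{thebibliography}

\end{document}
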